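# The Minimum Growth Rate of Fixed-Parameter Extrapolation

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\lambda\in\mathbb C$ be transcendental. One round of $\lambda$-extrapolation replaces a finite set $A\subseteq\mathbb C$ by $A\star A:=\{(1-\lambda)a+\lambda b: a,b\in A\}$. We show that the least possible size of $A\star A$ over all $N$-element sets, which is also the least possible size of $A+\lambda A$, is
$$(1+o(1))\,N e^{\sqrt{2\log N}}.$$
This gives an asymptotic formula in a problem of Konyagin & Łaba, where the best previous bounds determined only the order of magnitude of the exponent. The minimum is attained asymptotically by the sets obtained from $\{0,1\}$ by repeated extrapolation, which were studied by Pinch and by Fenner, Green & Homer. For sums of $r$ algebraically independent dilates we find the exponent asymptotically. For arbitrary complex dilates we show that its order of magnitude depends only on their transcendence degree.

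There are four parts. Part I develops entropy inequalities for sums of sets of polynomials. Part II proves the asymptotic formula, Part III treats several parameters, and Part IV lists open problems.

# Part I: Introduction and Basic Properties

## 1 Introduction

**Definition 1.1.** Fix $\lambda\in\mathbb C$, and write $a\star b:=(1-\lambda)a+\lambda b$.

1. The *generations* of $\lambda$ are $Q_\lambda^{(0)}:=\{0,1\}$ and $Q_\lambda^{(n+1)}:=Q_\lambda^{(n)}\star Q_\lambda^{(n)}$.
2. For $N\ge1$, let $M_\lambda(N):=\min\{|A\star A| : A\subseteq\mathbb C,\ |A|=N\}$.

A set is *$\lambda$-convex* if it is closed under $\star$. Thus $M_\lambda(N)$ measures how close a set of $N$ points can come to being $\lambda$-convex. Our main result says that for transcendental $\lambda$, no large set comes appreciably closer than the generations do.

**Theorem 1.2.** *If $\lambda$ is transcendental, then as $N\to\infty$,*
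$$M_\lambda(N)=\Bigl(1+O\bigl((\log N)^{-1/4}\log\log N\bigr)\Bigr)\,N e^{\sqrt{2\log N}}.$$
*The same formula holds for the minimum of $|A+\lambda A|$. Moreover, $|Q_\lambda^{(n+1)}|\sim M_\lambda(|Q_\lambda^{(n)}|)$ as $n\to\infty$.*

For nonzero $\lambda_1,\dots,\lambda_k\in\mathbb C$, let $M_{\lambda_1,\dots,\lambda_k}^{+}(N)$ be the minimum of $|A+\lambda_1A+\dots+\lambda_kA|$ over all $N$-element sets $A\subseteq\mathbb C$.

**Theorem 1.3.** *If $\lambda_1,\dots,\lambda_r$ are algebraically independent, then*
$$\log\frac{M^+_{\lambda_1,\dots,\lambda_r}(N)}{N}\sim(r+1)\,V_r^{1/(r+1)}(\log N)^{r/(r+1)},\qquad V_r:=\frac1{r!}\Bigl(\frac12+\dots+\frac1{r+1}\Bigr).$$

**Corollary 1.4.** *If $\mathbb Q(\lambda_1,\dots,\lambda_k)$ has transcendence degree $r\ge1$, then*
$$\log\bigl(M^+_{\lambda_1,\dots,\lambda_k}(N)/N\bigr)=\Theta\bigl((\log N)^{r/(r+1)}\bigr).$$

These results join two lines of earlier work. The first concerns $\lambda$-convexity. Pinch [15] described the generations explicitly and showed that for transcendental $\lambda$ the $n$th has $\prod_{k}\bigl(1+\binom nk\bigr)$ elements. Fenner, Green & Homer [6] studied extrapolation as a model of aperiodic crystal growth. Following an observation of Kurtz, they deduced from this count that a discrete $\lambda$-convex set with two or more points forces $\lambda$ to be algebraic. Campbell [2] has recently proved Pinch's conjecture describing the totally real algebraic integers for which such sets exist. Our subject is the rate of growth behind Kurtz's argument, for an arbitrary finite set.

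The second line concerns sums of dilates. For algebraic $\lambda$, the minimum of $|A+\lambda A|$ is linear in $N$, and its leading constant is known through work of Bukh [1], Krachun & Petrov [11], and Conlon & Lim [4]. The transcendental problem is due to Konyagin & Łaba [10]. They bounded the ratio $|A+\lambda A|/N$ below by $c\log N/\log\log N$, and they gave examples where it is $e^{O(\sqrt{\log N})}$. The lower bound was raised by Sanders [17], Schoen [19], and Sanders again [18]. Conlon & Lim [3] then reached $e^{c\sqrt{\log N}}$ for a small constant $c>0$, which is the best previous result known to us. The examples in [10] consist of polynomials in $\lambda$ with coefficients in a cube, and optimizing the cube gives the constant $2\sqrt{\log2}\approx1.67$ in the exponent. Theorem 1.2 improves both bounds until they agree to a factor $1+o(1)$.

Like Conlon & Lim, we treat the elements of $A$ as polynomials and work with their coefficients. In place of their compressions, we assign to each coefficient a conditional entropy and apply an isoperimetric inequality to the resulting sequence. The extremal sequence follows the binary entropy function, which explains the binomial coefficients in Pinch's count. The method is modeled on Knothe's proof of the Brunn–Minkowski inequality [9] and Gromov's proof of the isoperimetric inequality [8]. The main difficulty is that a sum of sets of $m$ and $m'$ integers may have only $m+m'-1$ elements. We must show that the total effect of the missing $1$, over all coefficients, tends to zero.

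## 2 Basics

Logarithms are natural, and $t_+:=\max(t,0)$. The letters $C$ and $c$ denote positive constants that may change from line to line. They are absolute in Part II and may depend on the parameters in Part III. A statement labeled "Fact" is routine and gets at most a hint of proof.

A *measure* is a finitely supported probability measure. We write $H(\mu)$ for its Shannon entropy and $\alpha(\mu)$ for the mass of its largest atom. The same letter $H$ is used for random variables and probability vectors. For $u\in[0,1]$ we put $H(u):=H(1-u,u)$. Then
$$H(u)\ge2u(1-u),\qquad H''(u)=-\frac1{u(1-u)},\qquad\int_0^1H(u)\,du=\frac12 .$$

For independent integers $Y\sim\mu$ and $Y'\sim\nu$, let
$$d(\mu,\nu):=H(Y-Y')-\tfrac12H(\mu)-\tfrac12H(\nu).$$
This quantity is nonnegative and symmetric, and it satisfies the triangle inequality [16, 20]. We also use Ruzsa's inequality for finite sets, $|A-A|\,|B|\le|A+B|^2$ [21, Lemma 2.6].

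**Fact 2.1.** *If $\lambda_1,\dots,\lambda_r$ are algebraically independent, then $M^+_{\lambda_1,\dots,\lambda_r}(N)$ is the minimum of $|A+x_1A+\dots+x_rA|$ over $N$-element sets $A\subseteq\mathbb Z[x_1,\dots,x_r]$.*

To see this, apply a $\mathbb Q(\lambda_1,\dots,\lambda_r)$-linear functional on $\mathbb C$ that is one-to-one on the given set, and clear denominators. Since $A\star A=(1-\lambda)\bigl(A+\frac\lambda{1-\lambda}A\bigr)$, the two minima in Theorem 1.2 are both equal to the minimum of $|A+xA|$ in $\mathbb Z[x]$.

We index the coefficients of a polynomial by $v\in\mathbb Z^r$, ordered lexicographically.

**Definition 2.2.** Let $X$ be a random polynomial taking finitely many values. Let $\mu_v$ be the conditional law of the coefficient $X_v$ given all earlier coefficients $X_{<v}$. This is a random measure on $\mathbb Z$. The *profile* of $X$ is the pair of sequences
$$h_v:=\mathbb E\,H(\mu_v),\qquad \alpha_v:=\mathbb E\,\alpha(\mu_v).$$
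The profile of a finite set is the profile of a uniformly random element.

**Fact 2.3.** *We have $\sum_vh_v=H(X)$, and $(h_v,\alpha_v)=(0,1)$ for all but finitely many $v$. The profile of $x^eX$ is $(h_{v-e},\alpha_{v-e})$.*

## 3 Sums in a single coefficient

The first lemma says that a large atom is costly. Its first inequality is close to a result of Green, Manners & Tao [7] on small values of $d$; we give a direct proof.

**Lemma 3.1.** *For all measures $\mu,\nu$ on $\mathbb Z$,*
$$1-\alpha(\nu)\le C\,d(\mu,\nu)\qquad\text{and}\qquad\alpha(\nu)H(\mu)\le C\,d(\mu,\nu).$$

*Proof.* Put $\alpha:=\alpha(\nu)$ and $\varepsilon:=1-\alpha$. We first claim that
$$\varepsilon\log(e/\varepsilon)\le C\,d(\nu,\nu).\tag{1}$$
Assume $\varepsilon>0$. Let $Y,Y'$ be independent with law $\nu$, and let $y$ be a median of $\nu$. After a reflection if necessary, $\beta:=\Pr(Y>y)$ satisfies $\varepsilon/2\le\beta\le1/2$.

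Let $q$ be the probability that $Y>Y'$. Let $q_1$ and $q_0$ be the probabilities of this event given $Y>y$ and given $Y\le y$. Then
$$q_1\ge1-\beta,\qquad q_0\le\tfrac12(1-\beta),\qquad q\le\tfrac12(1-\alpha^2)\le2\beta .$$
In particular $q_1-q=(1-\beta)(q_1-q_0)\ge1/8$.

Now $d(\nu,\nu)$ is the mutual information of $Y$ and $Y-Y'$. By data processing it is at least $\beta D$, where $D$ is the relative entropy of a coin of bias $q_1$ with respect to a coin of bias $q$. Pinsker's inequality gives $D\ge1/32$. Also
$$D\ge q_1\log(1/q)-\log2\ge\tfrac12\log\frac1{2\beta}-\log2.$$
Together these give $D\ge c\log(e/\beta)$, and (1) follows.

Since $d(\nu,\nu)\le2d(\mu,\nu)$, inequality (1) bounds both $\varepsilon$ and the binary entropy $H(\alpha)$ by $C\,d(\mu,\nu)$. This proves the first assertion.

For the second, let $Y\sim\mu$ and $Y'\sim\nu$ be independent, and let $\nu'$ be $\nu$ conditioned to avoid its largest atom. Concavity of entropy gives
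$$H(Y-Y')\ge\alpha H(\mu)+(1-\alpha)H(\nu')=\alpha H(\mu)+H(\nu)-H(\alpha).$$
Adding $H(Y-Y')\ge H(\mu)$, we get $\alpha H(\mu)\le2d(\mu,\nu)+H(\alpha)$. ∎

The next lemma is a discrete inequality of Prékopa–Leindler type. The loss in part (2) is linear in the atoms and proportional to $H(p)$. We will need both features.

**Lemma 3.2.** *Let $\mu_0,\dots,\mu_r$ be measures on $\mathbb Z$, and let $\phi_j$ be a real function on the support of $\mu_j$. Let $F(z)$ be the maximum of $\exp\sum_j\phi_j(y_j)$ over all representations $z=y_0+\dots+y_r$ with $y_j\in\operatorname{supp}\mu_j$, or $0$ if there is none. Put*
$$\Lambda:=\log\sum_zF(z)-\sum_j\mathbb E_{\mu_j}\phi_j .$$
*Then for every probability vector $p=(p_0,\dots,p_r)$:*

1. $\Lambda\ge\sum_jp_jH(\mu_j)$.
2. $\Lambda\ge\sum_jp_jH(\mu_j)+H(p)\bigl(1-\sum_j\alpha(\mu_j)\bigr)$.
3. *If $r=1$, then $\Lambda\ge\frac12H(\mu_0)+\frac12H(\mu_1)+c_0(1-\alpha(\mu_j))$ for $j=0,1$, where $c_0>0$ is absolute.*

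*Proof.* Let $Z$ be a sum of independent variables with laws $\mu_0,\dots,\mu_r$. Jensen's inequality gives $\log\sum_zF(z)\ge H(Z)+\mathbb E\log F(Z)$, so $\Lambda\ge H(Z)$. This proves (1). It also proves (3), by Lemma 3.1 with one measure reflected.

For (2), assume that $p_0$ is the largest weight. List the support of $\mu_j$ as $y_{j,0},y_{j,1},\dots$ in decreasing order of $\phi_j$. List the values of $F$ as $F_0\ge F_1\ge\cdots$. A sum of sets of integers of sizes $k_j+1$ has at least $\sum_jk_j+1$ elements. Hence
$$F_m\ge\exp\sum_j\phi_j(y_{j,k_j})\quad\text{whenever }m\le\sum_jk_j .\tag{2}$$

Let $u_j$ be the continuous piecewise linear function on $[0,1)$ that starts at $0$ and crosses each interval $[k,k+1)$ at constant speed in time $\mu_j(y_{j,k})$. Put $k_j:=\lfloor u_j\rfloor$ and $w_j:=u_j'$. Then
$$\int_0^1\log w_j\,dt=H(\mu_j),\qquad\int_0^1\phi_j(y_{j,k_j(t)})\,dt=\mathbb E_{\mu_j}\phi_j .$$
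The function $s:=u_0+\sum_{j\ge1}(u_j-1)_+$ is increasing and satisfies $\lfloor s\rfloor\le\sum_jk_j$. By (2),
$$\sum_mF_m\ge\int_0^1\exp\Bigl(\sum_j\phi_j(y_{j,k_j(t)})\Bigr)s'(t)\,dt,$$
so Jensen's inequality gives $\Lambda\ge\int_0^1\log s'$.

Let $b_j:=\mu_j(y_{j,0})\le\alpha(\mu_j)$. Then $s'(t)$ is the sum of $w_0(t)$ and of those $w_j(t)$ with $j\ge1$ and $t>b_j$. If $t>b_j$ for all $j\ge1$, concavity of the logarithm gives
$$\log s'\ge\sum_jp_j\log w_j+H(p).$$
These $t$ have measure at least $1-\sum_{j\ge1}\alpha(\mu_j)$. For the other $t$, we bound $s'$ below by each of its terms and get
$$\log s'\ge\sum_jp_j\log w_j-\sum_{j\ge1:\ t<b_j}p_j\log(w_j/w_0).$$
When $t<b_j$ we have $w_j=1/b_j$ and $w_0\ge1/\alpha(\mu_0)$. Thus
$$\int_0^{b_j}\log(w_j/w_0)\,dt\le b_j\log\frac{\alpha(\mu_0)}{b_j}\le\alpha(\mu_0).$$
Finally, $\sum_{j\ge1}p_j=1-p_0\le\log(1/p_0)\le H(p)$. Integrating over $t$ proves (2). ∎

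## 4 Sums of sets of polynomials

**Proposition 4.1.** *Let $X^0,\dots,X^r$ be random polynomials with values in finite sets $A_0,\dots,A_r$ and with profiles $(h^j,\alpha^j)$. For each $v$, let $\Gamma_v$ be either*

(a) $\sum_jp_jh^j_v+H(p)\bigl(1-\sum_j\alpha^j_v\bigr)_+$, *for some probability vector $p$ depending on $v$, or*

(b) $\frac12(h^0_v+h^1_v)+c_0(1-\alpha_v^j)$ *for some $j$, in the case $r=1$.*

*Then $\log|A_0+\dots+A_r|\ge\sum_v\Gamma_v$.*

*Proof.* For each $v$, select the corresponding part of Lemma 3.2. In case (a) this is part (2) if $\sum_j\alpha^j_v<1$ and part (1) otherwise. The selected bound has the form $\Lambda\ge\sum_j\gamma_{v,j}(\mu_j)$, where each $\gamma_{v,j}$ is a function of just one measure, and $\Gamma_v=\sum_j\mathbb E\,\gamma_{v,j}(\mu^j_v)$.

We may take $A_j$ to be the support of $X^j$. Let $v_1<\dots<v_m$ be the indices at which some element of some $A_j$ has a nonzero coefficient. At all other indices $\Gamma_v=0$. If $u$ lists the coefficients at $v_1,\dots,v_k$ of some element of $A_j$, let $A_j(u)$ be the set of elements of $A_j$ with this prefix, and put
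$$\Phi_j(u):=\mathbb E\Bigl[\sum_{l>k}\gamma_{v_l,j}(\mu^j_{v_l})\Bigm|X^j\in A_j(u)\Bigr].$$
We show by downward induction on $k$ that
$$\log|A_0(u_0)+\dots+A_r(u_r)|\ge\sum_j\Phi_j(u_j)$$
for all prefixes $u_0,\dots,u_r$ of length $k$. For $k=m$ both sides vanish.

For $k<m$, sort the sums by their coefficient $z$ at $v_{k+1}$. By the inductive hypothesis, at least $F(z)$ sums have coefficient $z$, where $F$ is formed from the functions $\phi_j(y):=\Phi_j(u_jy)$. Apply Lemma 3.2 to the conditional laws of the next coefficients given $u_0,\dots,u_r$. This gives the claim for $k$, and the case $k=0$ is the proposition. ∎

Coupling the coefficients independently instead gives control of the atoms.

**Proposition 4.2.** *Let $X,X'$ be random elements of a finite set $A$ of polynomials, with profiles $(h,\alpha)$ and $(h',\alpha')$. Then*
$$\sum_vh_v\alpha'_v\le C\Bigl(\log|A-A|-\tfrac12H(X)-\tfrac12H(X')\Bigr).$$

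*Proof.* Take $X$ and $X'$ independent. By the chain rule, and because conditioning cannot increase entropy,
$$H(X-X')\ge\sum_vH(X_v-X'_v\mid X_{<v},X'_{<v})=\tfrac12H(X)+\tfrac12H(X')+\sum_v\mathbb E\,d(\mu_v,\mu'_v).$$
By independence and Lemma 3.1, $h_v\alpha'_v=\mathbb E[H(\mu_v)\alpha(\mu'_v)]\le C\,\mathbb E\,d(\mu_v,\mu'_v)$. ∎

# Part II: One Parameter

## 5 The generations grow slowly

In this section $\lambda$ is transcendental, and we prove the upper bound in Theorem 1.2.

**Definition 5.1.** For $n\ge1$ and real $t\ge1$, let $A_{n,t}$ be the set of sums $\sum_{k=0}^nb_k\lambda^k(1-\lambda)^{n-k}$ with integer coefficients satisfying $b_0,b_n\in\{0,1\}$ and $0\le b_k\le t\binom nk$ for $0<k<n$. Let $P_n:=\prod_{k=0}^n\binom nk$.

Pinch's description of the generations [15, Corollary 4.1] says that $A_{n,1}=Q^{(n)}_\lambda$. The next fact follows from Pascal's rule, the linear independence of the numbers $\lambda^k(1-\lambda)^{n-k}$, and the estimate $\sum_{0<k<n}\binom nk^{-1}=O(1/n)$.

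**Fact 5.2.** *We have $A_{n,t}\star A_{n,t}\subseteq A_{n+1,t}$, and*
$$4t^{n-1}P_n\le|A_{n,t}|\le(1+O(1/n))\,4t^{n-1}P_n .$$

**Proposition 5.3.** *Uniformly for $1\le t\le3$, with $N:=4t^{n-1}P_n$,*
$$|A_{n+1,t}|=\bigl(1+O(n^{-1}\log^2n)\bigr)Ne^{\sqrt{2\log N}}.$$

*Proof.* We have $P_n/P_{n-1}=n^n/n!$. By Stirling's formula,
$$\log\frac{P_{n+1}}{P_n}=n+1-\tfrac12\log(2\pi n)+O(1/n).$$
Summing gives $2\log P_n=n^2+2n-n\log(2\pi n)+O(\log n)$. Therefore
$$\sqrt{2\log N}=n+1-\tfrac12\log(2\pi n)+\log t+O(n^{-1}\log^2n)=\log\frac{tP_{n+1}}{P_n}+O(n^{-1}\log^2n).$$
Now apply Fact 5.2. ∎

For large $n$ we have $P_{n+1}/P_n\le3^{n-1}$. So every large integer $N$ equals $4t^{n-1}P_n$ for some $n$ and some $t\in[1,3]$. Any $N$-element subset of $A_{n,t}$ gives the upper bound in Theorem 1.2. The case $t=1$ shows that the generations attain this bound asymptotically.

## 6 An isoperimetric inequality for sequences

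**Definition 6.1.** Let $g_a,\dots,g_b\ge0$ have sum $m^2/2$, where $m>0$. The *ramp* of $g$ on $[a,b]$ is the nondecreasing sequence $(p_i)$ with $p_i=0$ for $i\le a$, with $p_i=1$ for $i>b$, and with
$$m^2\int_{p_i}^{p_{i+1}}H(u)\,du=g_i\qquad(a\le i\le b).$$
We write $\delta_i:=p_{i+1}-p_i$.

Since $H(u)\ge\min(u,1-u)$, we have
$$\delta_i\le2\sqrt{g_i}/m.\tag{3}$$

**Lemma 6.2.** *For any numbers $\theta_i\in[0,1]$,*
$$\sum_{i=a}^bg_i\delta_i+\sum_i\theta_iH(p_i)\ \ge\ m-\frac2m\sum_{i=a}^bg_i(2-\theta_i-\theta_{i+1})-\varepsilon(m),$$
*where $\varepsilon(m)\le1/2$ always, and $\varepsilon(m)=O(m^{-1}\log m)$ as $m\to\infty$.*

*Proof.* Put $\vartheta_i:=\min(\theta_i,\theta_{i+1})$. Since $H(0)=H(1)=0$, the left side is at least $\sum_{i=a}^bT_i$, where
$$T_i:=g_i\delta_i+\tfrac12\vartheta_i\bigl(H(p_i)+H(p_{i+1})\bigr).$$
Terms with $g_i=0$ are nonnegative and may be dropped.

Fix $i$ with $g_i>0$, and let $I:=[p_i,p_{i+1}]$. Let $\bar H$ be the mean of $H$ on $I$, so that $g_i=m^2\delta_i\bar H$. The error in the trapezoid rule is
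$$\tau:=\bar H-\frac{H(p_i)+H(p_{i+1})}2=\frac1{2\delta_i}\int_I\frac{(u-p_i)(p_{i+1}-u)}{u(1-u)}\,du\le\int_I\min\Bigl(\frac12,\frac{\delta_i}{8u(1-u)}\Bigr)du .$$
Since $\tau\ge0$,
$$T_i\ge\bar H(m^2\delta_i^2+\vartheta_i)-\tau=\frac{2\sqrt{\vartheta_i}\,g_i}m+\bar H\bigl(m\delta_i-\sqrt{\vartheta_i}\bigr)^2-\tau .$$

Let $f(u):=\min\bigl(\frac12,\frac1{mu(1-u)}\bigr)$. If $m\delta_i\le2$, then $\tau\le\int_If$. If $m\delta_i>2$, then the square term is at least $\bar Hm\delta_i/2=\int_I\frac m2H$. So $\tau$ exceeds it by at most $\int_I\frac12(1-mH)_+$. This is again at most $\int_If$, because $mH(u)<1$ implies $f(u)=1/2$. In both cases
$$T_i\ge\frac{2\sqrt{\vartheta_i}\,g_i}m-\int_If .$$
Now use $\sqrt{\vartheta_i}\ge\theta_i+\theta_{i+1}-1$, sum over $i$, and take $\varepsilon(m):=\int_0^1f$. ∎

## 7 If $A+xA$ is small, then the profile of $A$ is rigid

Throughout this section and the next, $A\subseteq\mathbb Z[x]$ is finite, $S:=A+xA$, and $n:=\sqrt{2\log|A|}$ is sufficiently large. We assume that
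$$\log|S|\le n^2/2+n,\tag{4}$$
since otherwise the lower bound in Theorem 1.2 already holds for $A$. Let $X$ be uniform on $A$, with profile $(h,\alpha)$, and put
$$\theta_i:=(1-\alpha_i-\alpha_{i-1})_+,\qquad L:=3\log n .$$

Apply Proposition 4.1 to $X$ and $xX$. Choose the largest available $\Gamma_i$, and set $G_i:=\Gamma_i-\frac12(h_i+h_{i-1})$. Then
$$\sum_iG_i\le\log(|S|/|A|)\le n,\tag{5}$$
and for every $p\in[0,1]$,
$$G_i\ge(\tfrac12-p)(h_i-h_{i-1})+\theta_iH(p),\qquad G_i\ge c_0\bigl(1-\min(\alpha_i,\alpha_{i-1})\bigr).\tag{6}$$
In particular $G_i\ge\frac12|h_i-h_{i-1}|$.

**Lemma 7.1.** *Let $A'\subseteq A$ have profile $(h',\alpha')$, and suppose that $s:=\log(|A|/|A'|)\le n$. Then $h_i,h_i'\le2n$ for all $i$, and for $k\in\{-1,0,1\}$,*
$$\sum_i(h_i+h'_i)(\alpha_{i+k}+\alpha'_{i+k})\le Cn .$$

*Proof.* Since $A'+xA'\subseteq S$, the argument just given, applied to $A'$, shows that $\sum_i|h'_i-h'_{i-1}|\le2(n+s)\le4n$. The same bound holds for $h$. Both sequences have finite support, so they are bounded by $2n$.

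Ruzsa's inequality and (4) give $\log|A-A|\le n^2/2+2n$. The case $k=0$ now follows from four applications of Proposition 4.2. Shifting $h$ and $h'$ by one place changes the sum by $O(n)$, which gives the other cases. ∎

**Remark.** Take the ramp of $h$ over its whole support and use it in (6). Lemmas 6.2 and 7.1 then give $\log(|S|/|A|)\ge n-C$. This already proves Theorem 1.2 up to a constant factor. The remaining work replaces $C$ by $o(1)$.

The next lemma says that a large subset of $A$ cannot have a profile with a deep hole or a tall spike. Put
$$\rho_i:=\sum_{|k-i|\le1}(h_k+1-\alpha_k).$$

**Lemma 7.2.** *Let $A'$, $h'$ and $s$ be as in Lemma 7.1.*

1. *If $h'_i=0$, then $\min(h_{i-1},h_{i+1})\le s+C$.*
2. *For every finite set $J$ of indices, $\frac12\sum_{i\in J}h'_i\le s+C+\sum_{i\in J}\rho_i$.*

*Proof.* Let $(p_i)$ be the ramp of $g:=(h+h')/2$ on an interval containing its support. Here $m^2=n^2-s$, so $m\ge n-1$. By (3) and Lemma 7.1, every $\delta_i$ is at most $1/2$. Define
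$$\theta'_i:=(1-\alpha_i-\alpha_{i-1}-\alpha'_i-\alpha'_{i-1})_+,$$
$$U_i:=(1-p_i)h'_i+p_ih_{i-1}+\theta'_iH(p_i),\qquad W_i:=(1-p_i)h_i+p_ih'_{i-1}+\theta'_iH(p_i).$$
Summation by parts, followed by Lemmas 6.2 and 7.1 and then (4), gives
$$\sum_i(U_i+W_i)=2\sum_i\bigl(g_i+g_i\delta_i+\theta'_iH(p_i)\bigr)\ge n^2-s+2m-C\ge2\log|S|-s-C.$$

On the other hand, Proposition 4.1 for $A'+xA$ gives $\sum_iU_i\le\log|S|$. This remains true if any of the terms $U_i$ are replaced by $\max(h'_i,h_{i-1})$. Likewise $A+xA'$ gives $\sum_iW_i\le\log|S|$, and any of the terms $W_{i+1}$ may be replaced by $\max(h_{i+1},h'_i)$. Making both replacements for $i\in J$, we obtain $\sum_{i\in J}E_i\le s+C$, where
$$E_i:=\max(h'_i,h_{i-1})+\max(h'_i,h_{i+1})-U_i-W_{i+1}.$$
Note that
$$U_i+W_{i+1}\le(1+\delta_i)h'_i+p_ih_{i-1}+(1-p_{i+1})h_{i+1}+\theta'_i+\theta'_{i+1}.$$

If $h'_i=0$, then $p_{i+1}\ge p_i$ gives
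$$E_i\ge(1-p_i)h_{i-1}+p_{i+1}h_{i+1}-2\ge\min(h_{i-1},h_{i+1})-2.$$
Taking $J=\{i\}$ proves (1). In general $E_i\ge(1-\delta_i)h'_i-\rho_i$, because $\theta'_k\le1-\alpha_k$. This proves (2). ∎

**Corollary 7.3.** *If $h_{i-1},h_{i+1}\ge L$, then $\alpha_i\le Cn^{-3}$.*

*Proof.* For each possible value of $X_{<i}$, fix a most likely value of $X_i$. Let $A'$ consist of the elements of $A$ whose $i$th coefficient is the value fixed for their prefix. Then $|A'|=\alpha_i|A|$ and $h'_i=0$. Either $\alpha_i<e^{-n}$, or Lemma 7.2(1) gives $L\le\log(1/\alpha_i)+C$. ∎

It remains to control the coefficients of small entropy. We show that they occur only near the two ends of the profile.

**Lemma 7.4.** *If $h_k\le L$, then either $\sum_{i\le k}h_i\le CL^2$ or $\sum_{i\ge k}h_i\le CL^2$.*

*Proof.* Put $j:=\sum_{i<k}h_i$ and $j':=\sum_{i>k}h_i$. We assume $0<j\le j'$ and prove $j\le CL^2$. The other case is the same with left and right exchanged, since the inequalities we use are symmetric in this respect.

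*Step 1: a crude bound.* Suppose that $h$ has sum $m^2/2>0$ on an interval $[a,b]$. Use its ramp there in (6), and sum by parts. Lemma 6.2 and Lemma 7.1 (with $A'=A$) give
$$\sum_{i=a}^{b+1}G_i\ge m-\frac{Cn}m-\frac{h_{a-1}+h_{b+1}+1}2.\tag{7}$$

Let $\Omega:=\sum_{i\le k}G_i$. Apply (7) to the right of $k$, where $j'\ge n^2/5$. With (5), this gives
$$\Omega\le n-\sqrt{2j'}+CL\le2j/n+CL .$$
Applying (7) to the left of $k$ gives $\Omega\ge\sqrt{2j}-Cn/\sqrt j-CL$. Since $j\le n^2/4$, we have $2j/n\le\sqrt j$. Hence
$$(\sqrt2-1)\sqrt j\le Cn/\sqrt j+CL,$$
so $j\le Cn$ and $\Omega\le CL$. By (6),
$$\max_{i\le k}h_i\le CL,\qquad\sum_{i\le k}(1-\alpha_i)\le CL.\tag{8}$$

Thus $\rho_i\le CL$ for $i<k$, and $\sum_{i<k}\rho_i\le Cn$. We can therefore partition the indices $i<k$ with $h_i>0$ into $O(n)$ sets $J$, each with $\sum_{i\in J}\rho_i\le CL$.

*Step 2: very unlikely coefficients are rare.* For $f\in A$, let
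$$\iota_i(f):=-\log\Pr(X_i=f_i\mid X_{<i}=f_{<i})\ge0 .$$
Then $\mathbb E\,\iota_i(X)=h_i$, and $\sum_i\iota_i(f)=n^2/2$ for every $f\in A$. Let $T:=C_1L$, with $C_1$ a large constant. Fix one of the sets $J$, and put
$$A':=\{f\in A:\iota_i(f)>T\text{ for some }i\in J\}.$$

Suppose that $|A'|\ge n^{-3}|A|$, so that $s\le L$. Let $X'$ be uniform on $A'$. Each difference $\mathbb E\,\iota_i(X')-h'_i$ is an average of relative entropies, so it is nonnegative. These differences sum to $s$. Hence $\sum_{i\in J}h'_i\ge T-L$, which contradicts Lemma 7.2(2) if $C_1$ is large enough.

Summing over the sets $J$, we conclude that
$$\Pr\bigl(\iota_i(X)>T\text{ for some }i<k\bigr)\le Cn^{-2}.\tag{9}$$

*Step 3: the final bound.* We split $j=\sum_{i<k}\mathbb E\,\iota_i(X)$ into three contributions.

- A most likely value of $X_i$, fixed for each prefix, contributes at most $1-\alpha_i$, because $u\log(1/u)\le1-u$.
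- The other values with $\iota_i\le T$ contribute at most $T(1-\alpha_i)$.
- By (9), the values with $\iota_i>T$ contribute at most $(n^2/2)\cdot Cn^{-2}$ in total.

Now (8) gives $j\le CL^2$. ∎

## 8 No set grows more slowly

*Proof of Theorem 1.2.* By Fact 2.1 and Section 5, it remains to show that under assumption (4),
$$\log(|S|/|A|)\ge n-O(n^{-1/2}\log n).$$

By Lemma 7.4, each index $k$ with $h_k\le L$ has total entropy at most $CL^2$ on its left or on its right. For large $n$, every index of the first kind precedes every index of the second kind. Let $a-1$ be the last index of the first kind, and let $b+1$ be the first index of the second kind. Then $h_i>L$ on $[a,b]$, and the sum of $h$ on $[a,b]$ is $m^2/2$ with $m\ge n-CL^2/n$.

Let $(p_i)$ be the ramp of $h$ on $[a,b]$. Use it in (6) for all $i\in\mathbb Z$ and sum by parts. By (5) and Lemma 6.2, applied with all weights equal to $1$,
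$$\log\frac{|S|}{|A|}\ge\sum_{i=a}^bh_i\delta_i+\sum_i\theta_iH(p_i)\ge m-\varepsilon(m)-\sum_{i=a+1}^b(\alpha_{i-1}+\alpha_i)H(p_i).$$
The last sum is at most
$$H(p_{a+1})+H(p_b)+2\sum_{a<i<b}\alpha_i .$$

The interval $[a,b]$ has fewer than $n^2$ indices. So Corollary 7.3 gives $\sum_{a<i<b}\alpha_i=O(1/n)$. By (3) and Lemma 7.1, both $p_{a+1}=\delta_a$ and $1-p_b=\delta_b$ are $O(n^{-1/2})$. Hence $H(p_{a+1})+H(p_b)=O(n^{-1/2}\log n)$, which finishes the proof. ∎

**Remark.** For fixed $N$ and $M$, the condition $M_\lambda(N)\le M$ is first-order in $\lambda$ over the field $\mathbb C$. It therefore defines a finite or cofinite set. So for each $N$, the number estimated in Theorem 1.2 is the value of $M_\lambda(N)$ for all but finitely many $\lambda\in\mathbb C$.

# Part III: Several Parameters

## 9 Algebraically independent parameters

Let $\Delta:=\{(p_1,\dots,p_r):p_j\ge0,\ \sum_jp_j\le1\}$. We identify its points with probability vectors by setting $p_0:=1-\sum_{j\ge1}p_j$. Direct integration gives $\int_\Delta H=V_r$. Let $e_0:=0$, and let $e_1,\dots,e_r$ be the standard basis of $\mathbb Z^r$.

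We replace the ramp by a transport map, as in Cordero-Erausquin, Nazaret & Villani [5]. We use the following form of the theorems of Brenier and McCann [13, 14]; see also [5].

**Theorem 9.1 (Brenier, McCann).** *Let $f_1$ be a smooth, compactly supported probability density on $\mathbb R^r$, and let $f_2$ be a probability density on $\Delta$. There is a convex function $\Phi$ on $\mathbb R^r$ whose gradient $T$ lies in $\Delta$ almost everywhere and satisfies $f_1=f_2(T)\det D^2\Phi$ almost everywhere on $\{f_1>0\}$. Here $D^2\Phi$ is the pointwise Hessian, and*
$$\int f_1\operatorname{tr}D^2\Phi\le-\int T\cdot\nabla f_1 .$$

*Proof of Theorem 1.3.* We begin with the lower bound. Let $A\subseteq\mathbb Z[x_1,\dots,x_r]$ have profile $(h,\alpha)$, and put
$$\ell:=\log|A|,\qquad\kappa:=\log\frac{|A+x_1A+\dots+x_rA|}{|A|},\qquad\theta_v:=\Bigl(1-\sum_{j=0}^r\alpha_{v-e_j}\Bigr)_+ .$$
Proposition 4.1 gives
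$$\sum_v\max_{p\in\Delta}\Bigl[\sum_{j=1}^rp_j(h_{v-e_j}-h_v)+\theta_vH(p)\Bigr]\le\kappa.\tag{10}$$
Taking $p$ to be a vertex of $\Delta$ shows that $\sum_v|h_{v-e_j}-h_v|\le2\kappa$ for each $j$. Ruzsa's inequality gives $\log|A-A|\le\ell+2\kappa$. By Proposition 4.2 and the preceding bound, $\sum_vh_v(1-\theta_v)\le C\kappa$.

Extend $h$ and $\theta$ to step functions on $\mathbb R^r$ that are constant on unit cubes. Then $h$ has total variation at most $C\kappa$. For $R\ge1$, let $\psi$ be a smooth probability density supported in the ball of radius $R$, with $\|\nabla\psi\|_1\le C/R$. Put $g:=h*\psi$ and $\Theta:=\theta*\psi$. Then $\int g=\ell$, and
$$\|g(\cdot-e_j)-g+\partial_jg\|_1\le\|\partial_j^2g\|_1\le\frac{C\kappa}R,\qquad\int g\,(1-\Theta)\le CR\kappa.\tag{11}$$
The second estimate holds because translating $h$ by at most $2R$ changes it by at most $CR\kappa$ in $L^1$.

Each summand in (10) is a convex function of the values of $h$ and $\theta$. So by Jensen's inequality and (11), every measurable map $T:\mathbb R^r\to\Delta$ satisfies
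$$\int\bigl[-T\cdot\nabla g+\Theta H(T)\bigr]\le\kappa(1+C/R).$$

Take $T=\nabla\Phi$ from Theorem 9.1, with $f_1=g/\ell$ and $f_2=H/V_r$. Where $g>0$, consider the $r$ eigenvalues of $D^2\Phi$ together with $\Theta H(T)/g$. These $r+1$ nonnegative numbers have product $\Theta V_r/\ell$. The arithmetic–geometric mean inequality and (11) give
$$\kappa(1+C/R)\ge(r+1)\Bigl(\frac{V_r}\ell\Bigr)^{\frac1{r+1}}\int g\,\Theta^{\frac1{r+1}}\ge(r+1)\Bigl(\frac{V_r}\ell\Bigr)^{\frac1{r+1}}(\ell-CR\kappa).$$
With $R:=\ell^{1/(2r+2)}$, this yields $\kappa\ge(1-o(1))(r+1)V_r^{1/(r+1)}\ell^{r/(r+1)}$.

For the upper bound, let $\mathbf k=(k_0,\dots,k_r)$ range over the $D_n:=\binom{n+r}r$ nonnegative integer vectors with sum $n$. Write $\binom n{\mathbf k}$ for the multinomial coefficient. For $t\ge1$, put
$$B_{n,t}:=\Bigl\{\sum_{\mathbf k}b_{\mathbf k}\lambda_1^{k_1}\cdots\lambda_r^{k_r}: b_{\mathbf k}\in\mathbb Z,\ 0\le b_{\mathbf k}\le t\binom n{\mathbf k}\Bigr\},\qquad\Pi_n:=\sum_{\mathbf k}\log\binom n{\mathbf k}.$$
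Then $B_{n,t}+\sum_j\lambda_jB_{n,t}\subseteq B_{n+1,t}$. All but $r+1$ of the multinomial coefficients are at least $n$, so
$$0\le\log|B_{n,t}|-\Pi_n-D_n\log t\le Cn^{r-1}.$$
Stirling's formula gives $\Pi_n\sim V_rn^{r+1}$.

To estimate $\Pi_{n+1}-\Pi_n$, let $\mathbf k$ have sum $n+1$. Lowering a positive entry $k_j$ by one multiplies the multinomial coefficient by $k_j/(n+1)$. Average the logarithms of these identities with weights $k_j/(n+1)$, and sum over $\mathbf k$. The result is
$$\Pi_{n+1}=\frac{n+r+1}{n+1}\,\Pi_n+\sum_{\mathbf k}H\Bigl(\frac{\mathbf k}{n+1}\Bigr).$$
Hence $\Pi_{n+1}-\Pi_n\sim(r+1)V_rn^r$.

Given $N$, choose $n$ with $\Pi_n\le\log N<\Pi_{n+1}$, and choose $t$ with $\Pi_n+D_n\log t=\log N$. Then $\log t=O(1)$, and so
$$\log|B_{n+1,t}|=\log N+(1+o(1))(r+1)V_rn^r.$$
Since $\log N\sim V_rn^{r+1}$, any $N$-element subset of $B_{n,t}$ gives the required bound. ∎

## 10 Arbitrary parameters

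*Proof of Corollary 1.4.* Renumber so that $\lambda_1,\dots,\lambda_r$ form a transcendence basis. Omitting summands cannot enlarge a sumset, so Theorem 1.3 gives the lower bound.

For the upper bound, let $w_1,\dots,w_d$ be a basis of $\mathbb Q(\lambda_1,\dots,\lambda_k)$ over $\mathbb Q(\lambda_1,\dots,\lambda_r)$. Choose a nonzero $q\in\mathbb Z[\lambda_1,\dots,\lambda_r]$ such that each $q\lambda_jw_i$ is a combination of $w_1,\dots,w_d$ with coefficients in that ring.

Let $B_n$ consist of the sums $\sum_if_iw_i$, where each $f_i$ is an integer polynomial in $\lambda_1,\dots,\lambda_r$ of degree at most $n$ whose coefficients are at most $2^n$ in absolute value. There is an integer $C$ such that
$$q\,(B_n+\lambda_1B_n+\dots+\lambda_kB_n)\subseteq B_{n+C}$$
for all $n$. Also $\log|B_n|=d\binom{n+r}r\log(2^{n+1}+1)$. This has order $n^{r+1}$, and it increases by $O(n^r)$ when $n$ increases by one. Now take an $N$-element subset of the first $B_n$ with $|B_n|\ge N$. ∎

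# Part IV: Concluding Remarks

## 11 Conjectures and open problems

When the parameters satisfy algebraic relations, Corollary 1.4 gives only the order of the exponent. We expect that the sets grown from two points remain extremal.

**Conjecture 11.1.** *Let $\lambda_1,\dots,\lambda_k$ be nonzero and generate a field of transcendence degree $r\ge1$. Put $B_0:=\{0,1\}$ and $B_{n+1}:=B_n+\sum_j\lambda_jB_n$. Then $\log|B_n|\sim Vn^{r+1}$ for some $V>0$, and Theorem 1.3 holds with $V$ in place of $V_r$.*

A first test case is $A+\lambda A+(1+\lambda)A$. Our argument takes no account of the arithmetic of the coefficients, which should matter there.

Section 7 constrains the entropy profile of a nearly extremal set, but it does not describe the set itself. The sets $A_{n,t}$ show that the generations are not the only examples.

**Open Question 11.2.** Suppose that $\lambda$ is transcendental and $|A\star A|\sim M_\lambda(|A|)$. Must all but $o(|A|)$ points of $A$ lie in an affine image of a box in the basis $\lambda^k(1-\lambda)^{n-k}$, where the box has $(1+o(1))|A|$ points?

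Finally, for algebraic $\lambda$ the function $M_\lambda(N)$ is eventually of linear growth. By the remark in Section 8, it nevertheless agrees with the transcendental value over any given range of $N$, apart from finitely many $\lambda$.

**Open Question 11.3.** In terms of the degree and height of $\lambda$, at what size $N$ does the formula of Theorem 1.2 give way to linear growth?
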